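\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\BB}{\mathbb B}
\newcommand{\al}{\alpha}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\loc}{\mathrm{loc}}

\begin{document}

\title[Global rigidity from one periodic orbit]{Global rigidity of higher rank abelian Anosov actions from a single periodic orbit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a smooth $\ZZ^k$ action, $k\ge 2$, by transitive Anosov diffeomorphisms of an arbitrary closed manifold is smoothly conjugate to an affine action on an infranilmanifold, as soon as it is semisimple near one periodic point. For totally Anosov $\RR^k$ actions with dense compact orbits, a condition on one of these orbits yields a bi-homogeneous model. The coarse Lyapunov distributions may have any dimension, the exponents may be resonant or negatively proportional, and no invariant volume, conformal structure or bunching is assumed.
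\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The conjecture of Katok and Spatzier predicts that an Anosov action of a higher rank abelian group is smoothly conjugate to an algebraic action, unless it has a rank one factor. For $\ZZ^k$ actions on infranilmanifolds it was proved by Rodriguez Hertz and Wang \cite{RHW}, following \cite{RH} and \cite{FKS}. These proofs start from the Franks--Manning conjugacy to a linear model.

On a general manifold the model has to be constructed. This has been done for actions with many Anosov elements, an assumption which for $\RR^k$ actions cannot be dropped \cite{V}, and under further hypotheses on the coarse Lyapunov foliations. Kalinin and Spatzier \cite{KSp} and Spatzier and Vinhage \cite{SV} treat Cartan actions, where these foliations are one-dimensional. Kalinin and Sadovskaya \cite{KSa1,KSa2} treat totally non-symplectic (TNS) actions which are uniformly quasiconformal along them. Damjanovi\'c and Xu \cite{DX2} remove quasiconformality, for TNS actions which satisfy a non-resonance, joint integrability or pinching condition. Damjanovi\'c, Spatzier, Vinhage and Xu \cite{DSVX} allow higher dimensional foliations together with negatively proportional exponents, but for Anosov actions they assume a continuous Oseledets splitting with continuous invariant conformal structures. Restrictions of this kind pass to the applications. For example, the rigidity theorem of \cite{DX1} for diffeomorphism group valued cocycles reaches general manifolds through \cite{KSp}, and so only for Cartan actions.

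In this paper we replace these hypotheses by a condition on the germ of the action at one periodic point. Our main result says that if all non-trivial elements of a $\ZZ^k$ action are transitive Anosov diffeomorphisms, and the germ at one periodic point is semisimple, then the manifold is an infranilmanifold and the action is affine. A weak topological form of semisimplicity is enough. We prove a parallel statement for $\RR^k$ actions, where the higher rank assumption is also read off from one orbit. As far as we know, the literature contains no classification on general manifolds from such local data.

Our approach is as follows. The stabilizer of the periodic point $p$ acts non-discretely on each coarse Lyapunov leaf through $p$, and its closure contains a radial flow. Density of eigenvalues at a periodic point was used by Katok and Lewis \cite{KL} and by Rodriguez Hertz \cite{RH} to show that a given conjugacy is smooth. Here there is no conjugacy, and the flow exists on a single leaf. We therefore magnify its orbits at a homoclinic point, which brings them back to the same leaf in a new position, and sweep them out by the flow again. Each repetition gains one dimension. We run this induction twice. The first time it is applied to the zero set of a semicontinuous function which detects the fastest growing orbits, and it shows that all points have the same Lyapunov exponents. The second time it shows that H\"older invariant tensors are smooth.

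Several ingredients are borrowed. The semicontinuous function is a weak substitute, in the absence of fiber bunching, for the extremal norms of Barabanov and of Bochi and Garibaldi \cite{BGa}; it is built with slowly varying weights in the manner of Patterson \cite{Pat}. The passage from constant exponents to domination through \cite{BGo} is as in DeWitt and Gogolev \cite{DG}. The use of the $C^r$ section theorem near a Weyl chamber wall comes from \cite{KSa2} and \cite{DX1}. Concluding by means of an invariant connection and the theorem of Benoist and Labourie \cite{BL} is also a known strategy, see \cite{KSa2}.

\section{Setting and statements}

\subsection{Totally Anosov actions}\label{ss:totally}
Throughout, $M$ is a closed connected manifold, smooth means $C^\infty$, and $A\subset\RR^k$ is either $\ZZ^k$ or $\RR^k$, with $k\geq2$. Let $\al$ be a smooth action of $A$ on $M$, locally free if $A=\RR^k$. We write $ax$ for $\al(a)x$. Let $E^0$ be the distribution tangent to the orbits, so that $E^0=0$ if $A=\ZZ^k$. An element $a$ is \emph{Anosov} if there is an invariant splitting $TM=E^s_a\oplus E^0\oplus E^u_a$ in which $a$ uniformly contracts $E^s_a$ and uniformly expands $E^u_a$. The action is \emph{totally Anosov} if the directions of the Anosov elements are dense in the sphere.

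We use the standard description of such actions (see \cite{KSp}, \cite{SV} and Remark \ref{rem:halfspace}). There are a finite set $\Delta$ of non-zero linear functionals on $\RR^k$, no two positively proportional, and an invariant H\"older splitting
\[
TM=E^0\oplus\bigoplus_{\chi\in\Delta}E^\chi
\]
such that $a$ expands $E^\chi$ if $\chi(a)>0$ and contracts it if $\chi(a)<0$. The $E^\chi$ are the \emph{coarse Lyapunov distributions}, and the hyperplanes $\ker\chi$ are the \emph{walls}. Every intersection of unstable distributions of Anosov elements is tangent to an invariant continuous foliation with uniformly smooth leaves. In particular $E^\chi$ is tangent to such a foliation $W^\chi$.

\subsection{Conditions at a periodic point}
A point $p$ is \emph{periodic} if its stabilizer $\Lambda_p\subset A$ is a lattice in $\RR^k$. Let $H$ be a wall.
\begin{itemize}
\item $H=\ker\chi$ is \emph{irrational at $p$} if $\chi(\Lambda_p)$ is dense in $\RR$.
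\item $H$ is \emph{shear-free at $p$} if, for each of the one or two $\chi\in\Delta$ with kernel $H$, the maps
\[
\al(a)\colon W^\chi(p)\to W^\chi(p),\qquad a\in\Lambda_p,\ |\chi(a)|\le1,
\]
are equicontinuous at $p$.
\end{itemize}
The constant $1$ can be replaced by any $R>0$, since this changes the family by finitely many translations. We say that $p$ is \emph{shear-free} if every wall is shear-free at $p$.

\begin{remark}\label{rem:criteria}
The equicontinuity holds if the action of $\Lambda_p$ on $W^\chi(p)$ is topologically conjugate to a linear action which is diagonalizable over $\mathbb C$. Indeed, the logarithm of the modulus of each eigenvalue has the sign of $\chi$, so it is a multiple of $\chi$. Such a conjugacy exists if $\Lambda_p$ is diagonalizable on $E^\chi_p$ and some element contracts $E^\chi_p$ without resonances. This is because a non-resonant contraction is smoothly linearizable \cite{St}, and its smooth centralizer then consists of linear maps. In particular the condition is automatic when $\dim E^\chi=1$.
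\end{remark}

\subsection{Statements of the main results}
An \emph{infranilmanifold} is a quotient of a compact nilmanifold by a finite group of affine maps acting freely. A diffeomorphism of it is \emph{affine} if it lifts to the composition of an automorphism and a translation of the nilpotent group.

\begin{maintheorem}\label{thm:Z}
Let $\al$ be a smooth $\ZZ^k$ action, $k\ge2$, on a closed connected manifold. Suppose that all non-trivial elements are Anosov and one is transitive. If $\al$ has a shear-free periodic point, then $\al$ is smoothly conjugate to an affine action on an infranilmanifold.
\end{maintheorem}

The last hypothesis is necessary for $\al$ to be conjugate to an affine action with semisimple linear part. By Remark \ref{rem:criteria} it can often be verified from the eigenvalues of one matrix.

\begin{coro}\label{cor:two}
Let $f,g$ be commuting smooth diffeomorphisms of a closed connected manifold, with $f$ transitive and $f^mg^n$ Anosov for all $(m,n)\neq(0,0)$. Suppose that at one periodic orbit of $f$ the multipliers are distinct, and there is no resonance among the stable ones or among the unstable ones. Then $f$ and $g$ are simultaneously smoothly conjugate to affine maps of an infranilmanifold.
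\end{coro}

Here a resonance is a relation $\mu_i=\prod_j\mu_j^{m_j}$ with integers $m_j\ge0$ and $\sum m_j\ge2$. For general totally Anosov actions our assumption is the following.
\begin{itemize}
\item[$(*)$] Periodic points are dense in $M$, and for every wall there is a periodic point at which this wall is irrational and shear-free.
\end{itemize}

\begin{maintheorem}\label{thm:R}
Let $\al$ be a totally Anosov $\RR^k$ action satisfying $(*)$. Then there are a connected Lie group $G$, a discrete subgroup $\Gamma$, a closed connected subgroup $L$, and a homomorphism from $\RR^k$ to the centralizer of $L$, such that the lift of $\al$ to a finite cover of $M$ is smoothly conjugate to the action by left translations on $L\backslash G/\Gamma$.
\end{maintheorem}

Both theorems follow from a more general one.

\begin{maintheorem}\label{thm:main}
Let $\al$ be a totally Anosov action of $\ZZ^k$ or $\RR^k$ satisfying $(*)$.
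\begin{enumerate}
\item Each $E^\chi$ is a direct sum of H\"older invariant subbundles $E_\lambda$, indexed by distinct positive multiples $\lambda$ of $\chi$, such that
\[
\log\|D\al(a)v\|=\lambda(a)+o(|a|)\qquad (|a|\to\infty)
\]
uniformly over unit vectors $v\in E_\lambda$.
\item The subbundles $E_\lambda$ are smooth, and they are parallel for a smooth invariant connection whose torsion and curvature are parallel.
\item If $A=\ZZ^k$, then $\al$ is smoothly conjugate to an affine action on an infranilmanifold.
\end{enumerate}
\end{maintheorem}

\begin{remark}
These results do not settle the whole conjecture for totally Anosov actions. We do not treat a wall which has shear at every periodic point, as happens for affine actions with Jordan blocks. Nor do we treat a wall which is rational at every periodic point; this is where rank one factors occur, and for Cartan actions they are constructed in \cite{SV}. In Theorem \ref{thm:R} we do not prove that $L$ can be chosen compact.
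\end{remark}

\begin{remark}
In \cite{DX1} an action is called \emph{full} if it has at least two walls and each $E^\chi$ is the unstable distribution of some element. The cocycle rigidity theorem proved there for full actions on infranilmanifolds now applies, on any closed manifold, to every full action as in Theorem \ref{thm:Z}. The action need not be Cartan, and $k=2$ is allowed.
\end{remark}

Outline of the paper: Section \ref{s:prel} collects general estimates. In Section \ref{s:leaf} we construct the radial flow and the induction step. Section \ref{s:exp} shows that the exponents are constant, and Section \ref{s:smooth} that invariant sections are smooth. The main results are deduced in Section \ref{s:proofs}.

\section{Preliminaries}\label{s:prel}

From now on $\al$ is totally Anosov and satisfies $(*)$. The letter $C$ denotes constants which may change from line to line.

\subsection{Growth of linear cocycles}
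\begin{lemma}\label{l:growth}
Let $\al$ lift to an action by automorphisms of a continuous vector bundle $\cE$, and put $\ell(a)=\log\max_x\|a|_{\cE_x}\|$. There is a convex positively homogeneous function $\bar\ell$ on $\RR^k$ with
\[
\bar\ell(a)\le\ell(a)\le\bar\ell(a)+o(|a|).
\]
If $\cE$ is an exterior power of a continuous invariant subbundle of $E^\chi$, then $\bar\ell$ is a constant multiple of $\chi$ on each side of $\ker\chi$.
\end{lemma}
\begin{proof}
The function $\ell$ is subadditive, and $|\ell(a)-\ell(a')|\le C(1+|a-a'|)$. So $\bar\ell(a)=\lim\ell(na)/n=\inf\ell(na)/n$ extends to a Lipschitz, subadditive, positively homogeneous function. Approximating all directions by finitely many gives the upper bound.

In the second case $\bar\ell\le0$ where $\chi\le0$. Since $\bar\ell(b)+\bar\ell(-b)\ge0$, it vanishes on $\ker\chi$. By subadditivity it is then invariant under translations by $\ker\chi$.
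\end{proof}

In particular $a$ contracts $E^\chi$, and distances along $W^\chi$, exponentially in $|a|$, uniformly for $a$ within bounded distance of a closed cone contained in $\{\chi<0\}\cup\{0\}$.

\begin{remark}\label{rem:halfspace}
The first assertion explains why the splitting in Section \ref{ss:totally} requires no invariant measure. The stable and unstable projections of commuting Anosov elements commute, so they define a joint splitting. On each piece other than $E^0$, the open convex cone $\{\bar\ell<0\}$ and its negative are disjoint and have dense union. Hence they are half-spaces.
\end{remark}

\subsection{Local product structure}
Let $f$ be an Anosov element, with stable and unstable foliations $W^s$ and $W^u$. For nearby points $z,w$ let $[z,w]$ be the unique point of $W^u_{\loc}(z)$ which lies on $W^s_{\loc}(ew)$ for a small $e\in A$. By uniqueness, $a[z,w]=[az,aw]$ if $a$ ranges in a bounded set and $z,w$ are close enough.

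\begin{lemma}\label{l:dense}
Let $U$ be a non-empty open subset of an unstable leaf. There are a compact set $K\subset U$ and $R>0$ such that, for every $x\in M$, the stable ball $W^s_R(ex)$ meets $K$ for some $e\in A$ with $|e|\le R$.
\end{lemma}
\begin{proof}
The closure $Y$ of $A\cdot W^s(x)$ is invariant and saturated by $W^s$. If a periodic point $q$ is close to $Y$, then $W^u(q)$ meets $Y$. Some element of $\Lambda_q$ contracts $W^u(q)$ to $q$, so $q\in Y$. As periodic points are dense, $Y$ is open, and $Y=M$. By local product structure $A\cdot W^s(x)$ meets $U$. The intersection is transverse and persists for nearby $x$, so compactness of $M$ gives $K$ and $R$.
\end{proof}

\subsection{Regularity along foliations}
We need the following case of the $C^r$ section theorem \cite{HPS}; see also \cite{KSa2,DX1}.

\begin{lemma}\label{l:section}
Let a smooth diffeomorphism expand an invariant foliation $W$ with uniformly smooth leaves, and let it lift to an automorphism of a vector bundle $\cE$. Suppose that the bundle and the lift are uniformly smooth along $W$. If $\cE=\cE_1\oplus\cE_2$ is a continuous invariant splitting and $\cE_1$ dominates $\cE_2$, then $\cE_1$ is uniformly smooth along $W$.
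\end{lemma}

\begin{lemma}\label{l:journe}
Let $\al$ lift smoothly to a smooth vector bundle. A continuous invariant section which is uniformly smooth along every $W^\chi$ is smooth.
\end{lemma}
\begin{proof}
Journ\'e's lemma \cite{J} states that a function which is uniformly smooth along two transverse foliations with uniformly smooth leaves is uniformly smooth. Take a generic plane through an Anosov element $a$. Order the $\chi$ with $\chi(a)>0$ by the angle of their restrictions to this plane. Each sum $E^{\chi_1}\oplus\dots\oplus E^{\chi_i}$ is then of the form $E^u_a\cap E^u_{a'}$, so it is integrable. Repeated use of Journ\'e's lemma gives smoothness along $W^u_a$, and likewise along $W^s_a$. Invariance gives smoothness along the leaves tangent to $E^0\oplus E^s_a$, and one more application finishes the proof.
\end{proof}

We write $\|u\|_r$ for the supremum of the $r$-th derivative of $u$.

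\begin{lemma}\label{l:LY}
Let $\BB\subset\RR^d$ be a closed ball centered at $0$. Let $F_n\colon\BB\to\BB$ satisfy $F_n(0)=0$ and $\|F_n\|_1\le\frac12$, and let $G_n$ be matrix valued functions with $\|G_n\|_0\le K$. Suppose that both sequences are bounded in $C^\infty$, and that $u_{n+1}=G_n\cdot(u_n\circ F_n)$ with $u_0$ smooth. Then
\begin{equation}\label{e:LY}
\|u_{n+1}\|_r\le 2^{1-r}K\|u_n\|_r+C_r\|u_n\|_0 .
\end{equation}
In particular, if $(u_n)$ is bounded in $C^0$, it is bounded in $C^\infty$.

The same holds for derivatives along foliations $\mathcal F_n$ of $\BB$, provided that the plane fields $T\mathcal F_n$ are bounded in $C^\infty$, that $F_n$ maps leaves of $\mathcal F_{n+1}$ into leaves of $\mathcal F_n$, and that $u_0$ has bounded derivatives of all orders along $\mathcal F_0$.
\end{lemma}
\begin{proof}
By the chain rule, $D^ru_{n+1}$ is the sum of a term of norm at most $2^{-r}K\|u_n\|_r$ and of bounded multiples of lower derivatives of $u_n$ at points of $\frac12\BB$. By interpolation these are at most $\varepsilon\|u_n\|_r+C_\varepsilon\|u_n\|_0$. This gives \eqref{e:LY}. For large $r$ we iterate it, and we interpolate for the smaller $r$. Along leaves we use the induced Riemannian connection. The leaves have uniformly bounded geometry and extend a definite distance around each point of $\frac12\BB$, so the same argument applies.
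\end{proof}

\section{The coarse Lyapunov leaf of the periodic point}\label{s:leaf}

Fix $\chi\in\Delta$, and a periodic point $p$ at which $H=\ker\chi$ is irrational and shear-free. Write $\Lambda=\Lambda_p$, $W=W^\chi$ and $d=\dim E^\chi$. Choose a non-zero $b\in H$ which lies on no other wall, and put
\[
E^{uu}=\bigoplus_{\chi'(b)>0}E^{\chi'},\qquad E^{ss}=\bigoplus_{\chi'(b)<0}E^{\chi'}.
\]
Let $E^-$ be the coarse Lyapunov distribution negatively proportional to $\chi$. These three distributions, any of which may be zero, are tangent to foliations $W^{uu}$, $W^{ss}$, $W^-$. Choose $a_0\in\Lambda$ with $\chi(a_0)>0$, so close in direction to $b$ that $f=\al(a_0)$ has
\[
E^u=E^\chi\oplus E^{uu},\qquad E^s=E^-\oplus E^{ss},
\]
and $E^{uu}$ dominates $E^\chi$. We may replace $f$ by a positive power at any time.

\subsection{The radial flow}
\begin{lemma}\label{l:flow}
\begin{enumerate}
\item A subset of $\Lambda$ on which $\chi$ is bounded acts on $W(p)$ by a family which is precompact in the $C^\infty_{\loc}$ topology.
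\item There is a smooth flow $\phi_t$ on $W(p)$ such that each $\phi_t$ is a $C^\infty_{\loc}$ limit of elements of $\Lambda$ with $\chi$ bounded. Its generator $X$ vanishes at $p$, and the eigenvalues of $DX(p)$ have positive real parts.
\item There is a sequence $a_n\in\Lambda$, tending to infinity within bounded distance of the ray through $-b$, which converges to the identity on $W(p)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The map $f^{-1}$ contracts $W(p)$ to $p$. By the normal form theorem \cite{GK}, there is a diffeomorphism $(W(p),p)\to(\RR^d,0)$ which conjugates the smooth centralizer of this contraction into a Lie group $\mathcal P$ of polynomial diffeomorphisms of bounded degree. Such polynomials have bounded coefficients if they are equicontinuous at $0$. The set $\{|\chi|\le R\}\cap\Lambda$ is symmetric, so its image in $\mathcal P$ is precompact. This proves (1).

Let $\bar\Lambda$ be the closure of the image of $\Lambda$ in $\mathcal P$. The logarithm of the Jacobian at $0$ has the sign of $\chi$ on $\Lambda$, so it is a positive multiple of $\chi$. Hence $\chi$ defines a continuous homomorphism $\bar\Lambda\to\RR$. It is proper by (1) and has dense image, so it is onto. Therefore the Lie group $\bar\Lambda$ contains a one-parameter subgroup with $\chi(\phi_t)=t$. Up to an element of a fixed compact set, $\phi_{-t}$ equals $f^{-n}$ with $n=\lfloor t/\chi(a_0)\rfloor$. Thus
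\begin{equation}\label{e:contract}
\phi_{-t}x\to p\quad\text{and}\quad D\phi_{-t}(x)\to0\qquad(t\to+\infty)
\end{equation}
for all $x\in W(p)$, and (2) follows.

For (3), take $c_n\in\Lambda$ with $|c_n+nb|$ bounded, choose a subsequence $c_{n_i}$ converging in $\bar\Lambda$, and use the differences $c_{n_{2i}}-c_{n_i}$.
\end{proof}

\subsection{Two holonomies}
By Lemma \ref{l:section}, $W^{uu}$ is a smooth foliation of $W^u(p)$. Projection to $W(p)$ along it is defined near $p$ and commutes with $f^{-1}$. Using $\pi=f^n\pi f^{-n}$ we extend it to a smooth map
\[
\pi\colon W^u(p)\to W(p),\qquad x\in W^{uu}(\pi x).
\]
It commutes with each element of $\Lambda$ near $p$, hence everywhere. On every leaf of $W$ in $W^u(p)$ it is a local diffeomorphism. For the sequence of Lemma \ref{l:flow}(3) and $x\in W^u(p)$ we have
\begin{equation}\label{e:pi}
a_nx\to\pi x,\qquad D\al(a_n)|_{E^\chi_x}\to D\pi|_{E^\chi_x}.
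\end{equation}
The first limit holds because $a_n$ contracts $W^{uu}$ and $a_n\pi x\to\pi x$. The second follows by differentiating $\pi\circ\al(a_n)=\al(a_n)\circ\pi$, since $D\pi$ is the identity on $E^\chi_{\pi x}$.

Identify $(W(p),p)$ with $(\RR^d,0)$. Choose a Euclidean norm whose small balls are invariant under $\phi_{-t}$ for $t\ge0$. Let $\BB$ be the closed ball of a small radius $\delta$, which we may decrease later. Passing to a power of $f$, we assume $\|Df^{-1}\|\le\frac14$ on $\BB$.

Let $z\in W^s(p)$. The local leaves of $W$ through $f^nz$ converge smoothly to the one through $p$. So for large $n$ there are smooth embeddings $\kappa_n\colon3\BB\to W(f^nz)$, with $\kappa_n(0)=f^nz$, which converge in $C^\infty$ to the inclusion. The maps
\[
F_n=\kappa_n^{-1}\circ f^{-1}\circ\kappa_{n+1}\colon\BB\to\BB
\]
converge in $C^\infty$ to $f^{-1}$, and for large $n$ they are as in Lemma \ref{l:LY}.

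\begin{lemma}\label{l:hol}
If $\delta$ is small, then for large $n$ there are continuous maps $h_n\colon\BB\to W(p)$, converging uniformly to the inclusion, with $\kappa_n(x)\in A\cdot W^s(h_n(x))$.
\end{lemma}
\begin{proof}
We first show that $v=[z',w]$ lies in $W_{\loc}(z')$ whenever $z'\in W^s(p)$ and $w\in W(p)$ are close to $p$ in their leaves. Take $c_i\in\Lambda$ with $c_0=0$ and $|c_i-ib|$ bounded. These elements are equicontinuous at $p$ on $W(p)$ and on $W^-(p)$, and uniformly Lipschitz along $W^{ss}$. Hence they are equicontinuous at $p$ on $W^s(p)$. So $c_iz'$ and $c_iw$ stay close to $p$. The steps $c_{i+1}-c_i$ are bounded, and induction gives $c_iv=[c_iz',c_iw]$. Thus $c_iv$ stays close to $c_iz'$ in its unstable leaf.

Let $v'$ be the point of $W_{\loc}(z')\cap W^{uu}_{\loc}(v)$. The same induction, for the local product structure of $W$ and $W^{uu}$, gives $c_iv\in W^{uu}_{\loc}(c_iv')$ for all $i$. Since $-c_i$ contracts $W^{uu}$ exponentially, $v=v'$.

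It follows that $w\mapsto\kappa_n^{-1}[f^nz,w]$ is a continuous injection $2\BB\to\RR^d$. It converges uniformly to the inclusion, so by degree theory its image eventually contains $\BB$. Let $h_n$ be its inverse.
\end{proof}

\subsection{Enlarging a foliation}\label{ss:enlarge}
A \emph{$j$-box} is a smooth embedding $\Theta\colon Q^j\times Q^{q}\to W(p)$, where $Q^j$ and $Q^q$ are closed cubes and $q=d-j$. The maps $\Theta(\cdot,s)$ are its \emph{plaques}, and $ds_1\wedge\dots\wedge ds_q$ is its \emph{conormal form}. We now describe how to pass from a $j$-box with $j<d$ to a $(j+1)$-box.

Let $O$ be the interior of the image of $\Theta$. By Lemma \ref{l:dense} applied to the point $p$, there are $y\in\pi^{-1}(O)$ and $e\in A$ with $z=ey\in W^s(p)$. For large $n$ the map
\[
\Phi_n=\pi\circ\al(-e)\circ f^{-n}\circ\kappa_n\colon\BB\to O
\]
is an embedding, whose image shrinks to $\pi y$. Let $\omega_n$ be the pull-back of the conormal form by $\Phi_n$. It is closed, decomposable and nowhere zero, and $\omega_{n+1}=F_n^*\omega_n$.

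\begin{lemma}\label{l:limit}
A subsequence of $\omega_n/\|\omega_n\|_0$ converges in $C^\infty(\BB)$ to a form $\omega$. Any such limit is closed and decomposable at every point, and $\iota_X\omega$ is not identically zero.
\end{lemma}
\begin{proof}
There is $K_1$ with $|\omega_{n+1}(0)|\ge K_1^{-1}|\omega_n(0)|$, so $(2K_1)^n\|\omega_n\|_0\to\infty$. At the infinitely many $n$ where this sequence reaches a new maximum,
\[
\|\omega_i\|_0\le(2K_1)^{n-i}\|\omega_n\|_0\qquad(i\le n).
\]
Iterating \eqref{e:LY} with $r$ large gives $\|\omega_n\|_r\le C_r\|\omega_n\|_0$ for these $n$. So a subsequence converges. The limit is closed, decomposable and not identically zero.

If $\iota_X\omega$ vanished identically, then $\mathcal L_X\omega=d\iota_X\omega=0$, and $\omega=\phi_{-t}^*\omega$ on $\BB$ for all $t\ge0$. Since $q\ge1$, \eqref{e:contract} would give $\omega=0$.
\end{proof}

Choose an interior point $x_0$ of $\BB$ with $\iota_X\omega(x_0)\ne0$. Near $x_0$ the kernel of $\omega$ is tangent to a $j$-dimensional foliation. Take a chart $\Psi(u,s)$ centered at $x_0$ in which its leaves are $s=\mathrm{const}$. Since $X(x_0)$ is not tangent to the leaf, we may assume $ds_1(X(x_0))\neq0$. On a small cube,
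\begin{equation}\label{e:enlarge}
\Theta'\big((u,t),(s_2,\dots,s_q)\big)=\phi_t\Psi(u,0,s_2,\dots,s_q)
\end{equation}
is a $(j+1)$-box. We call it an \emph{enlargement} of $\Theta$. Its conormal form at $x_0$ is proportional to $\iota_X\omega(x_0)$.

Along the subsequence, the integrable plane fields $\ker\omega_n$ converge smoothly to $\ker\omega$ near $x_0$. Writing their leaves as graphs in the chart $\Psi$, we obtain the following fact.
\begin{itemize}
\item[(P)] Each map $\Psi(\cdot,s)$ is a $C^\infty$ limit, uniformly in $s$, of maps $\theta_n$ into the interior of $\BB$ whose images lie in single leaves of $\ker\omega_n$.
\end{itemize}

\section{Constancy of the Lyapunov exponents}\label{s:exp}

We keep the notation of Section \ref{s:leaf} and fix $1\le m\le d$. By Lemma \ref{l:growth} there is $\beta=\beta_m$ such that the cocycle
\[
B(a,x)=e^{-\beta\chi(a)}\textstyle\bigwedge^m\big(D\al(a)|_{E^\chi_x}\big)
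\]
has the following property. The function $\psi(a)=\log\max_x\|B(a,x)\|$ is non-negative on $\{\chi\ge0\}$, and it is $o(|a|)$ on every half-space $\{\chi\ge-R\}$. The aim of this section is the matching lower bound.

\begin{prop}\label{p:exp}
$\frac1n\log\|B(na_0,x)\|\to0$ uniformly in $x\in M$.
\end{prop}

\subsection{An extremal function}
\begin{lemma}\label{l:N}
There are $\theta>0$ and an upper semicontinuous function $N\colon M\to[0,1]$, not identically zero, such that
\begin{align}
N(x)&\le\|B(a,x)\|\,N(ax)&&(a\in A,\ x\in M),\label{e:N1}\\
|N(x)-N(y)|&\le C\,d(x,y)^\theta&&(y\in W^s_{\loc}(x)).\label{e:N2}
\end{align}
\end{lemma}
\begin{proof}
Let $\cC$ be a closed round cone about $a_0$ which meets the walls only at $0$. For integers $m_n$ to be chosen, put
\begin{gather*}
w_n(a)=e^{-|a-m_na_0|/n},\qquad S_n=\sup_{a\in\cC\cap A}w_n(a)e^{\psi(a)},\\
N_n(x)=S_n^{-1}\sup_{a\in\cC\cap A}w_n(a)\|B(a,x)\|.
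\end{gather*}
Then $1\le S_n<\infty$ and $\sup N_n=1$. If $a$ is within distance $n$ of $\partial\cC$, then $|a-m_na_0|\ge\varepsilon(|a|+m_n)-Cn$ for a fixed $\varepsilon>0$. So we can take $m_n$ so large that $w_n(a)e^{\psi(a)}\le1/n$ for all such $a\in\cC\cap A$. Define
\[
N(x)=\limsup_{n\to\infty,\ x'\to x}N_n(x').
\]
This function is upper semicontinuous, and its maximum is $1$ by compactness.

Let $c\in A$ and $n\ge|c|$. If $a\in\cC$ is farther than $n$ from $\partial\cC$, then $a-c\in\cC$. Also $B(a,x)=B(a-c,cx)B(c,x)$. Hence
\[
N_n(x)\le e^{|c|/n}\|B(c,x)\|N_n(cx)+1/n,
\]
and \eqref{e:N1} follows.

For \eqref{e:N2}, let $a\in\cC\cap A$ and $y\in W^s_{\loc}(x)$. Put $l=\lceil|a|\rceil$, and choose $0=c_0,c_1,\dots,c_l=a$ in $A$ with $|c_i-ia/l|\le k$. Then $d(c_ix,c_iy)\le Ce^{-\gamma i}d(x,y)$ for a fixed $\gamma>0$. The cocycle is $\theta$-H\"older for some $\theta$. So there are isometries $I_i$ from the fiber over $c_ix$ to the fiber over $c_iy$ such that
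\[
D_i=B(c_{i+1}-c_i,c_iy)I_i-I_{i+1}B(c_{i+1}-c_i,c_ix)
\]
has norm at most $Ce^{-\gamma\theta i}d(x,y)^\theta$. We have
\[
B(a,y)I_0-I_lB(a,x)=\sum_{i=0}^{l-1}B(a-c_{i+1},c_{i+1}y)\,D_i\,B(c_i,x).
\]
The point $a-c_{i+1}$ is within bounded distance of $\cC\cap A$, so
\[
w_n(a)e^{\psi(a-c_{i+1})}\le Ce^{i/n}S_n .
\]
Moreover $\|B(c_i,x)\|\le Ce^{\gamma\theta i/3}$. For $n\ge3/(\gamma\theta)$ we sum a geometric series and get
\[
w_n(a)\,\big|\,\|B(a,y)\|-\|B(a,x)\|\,\big|\le CS_n\,d(x,y)^\theta,
\]
with $C$ independent of $n$ and $a$. Thus the $N_n$ satisfy \eqref{e:N2} uniformly. The estimate passes to $N$ because local stable leaves vary continuously.
\end{proof}

Let $Z=\{N=0\}$ and $Z_p=Z\cap W(p)$.

\begin{lemma}\label{l:Z}
The set $Z$ is invariant under $A$ and saturated by $W^s$. The set $Z_p$ is invariant under $\phi_t$, and $\pi^{-1}(Z_p)\subset Z$.
\end{lemma}
\begin{proof}
Invariance under $A$ follows from \eqref{e:N1}. If $x\in Z$ and $y\in W^s(x)$, then
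\[
N(y)\le e^{\psi(na_0)}N(f^ny)\le Ce^{\psi(na_0)}d(f^nx,f^ny)^\theta\to0 .
\]
Next, if $c_nx\to x'$ and $\|B(c_n,x)\|$ is bounded, then \eqref{e:N1} and upper semicontinuity give $N(x)\le CN(x')$. By Lemma \ref{l:flow}(2) this applies to $x\in W(p)$ and $x'=\phi_tx$, for every real $t$. By \eqref{e:pi} it applies to $x\in W^u(p)$ and $x'=\pi x$.
\end{proof}

\subsection{The first induction}
\begin{lemma}\label{l:open}
$N$ is bounded below by a positive constant on a non-empty open subset of $W(p)$.
\end{lemma}
\begin{proof}
The sets $\{N\ge1/i\}$ are closed. By the Baire theorem it suffices to show that $Z_p$ is not dense in $W(p)$. Suppose that it is dense.

Call a continuous map from a cube to $W(p)$ \emph{approximable} if it is a uniform limit of continuous maps into $Z_p$. This property is preserved by uniform limits and by precomposition with continuous maps. We show that for each $j\le d$ there is a $j$-box whose plaques are all approximable. For $j=0$ the plaques are points, and the claim is the density of $Z_p$.

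Let $\Theta$ be such a box with $j<d$, and use the notation of Section \ref{ss:enlarge}. If $\Phi_n(x)\in Z_p$, then $\kappa_n(x)\in Z$ by Lemma \ref{l:Z}. Lemmas \ref{l:hol} and \ref{l:Z} then give $h_n(x)\in Z_p$. That is,
\begin{equation}\label{e:back}
h_n\big(\Phi_n^{-1}(Z_p)\big)\subset Z_p .
\end{equation}
Take $\theta_n\to\Psi(\cdot,s)$ as in (P). The map $\Phi_n\circ\theta_n$ takes values in one plaque of $\Theta$, so it is approximable. Since $\Phi_n$ is an open embedding of the interior of $\BB$, the map $\theta_n$ is a uniform limit of continuous maps into $\Phi_n^{-1}(Z_p)$. By \eqref{e:back}, $h_n\circ\theta_n$ is approximable, and so is its limit $\Psi(\cdot,s)$. As $Z_p$ is invariant under $\phi_t$, the plaques of the enlargement \eqref{e:enlarge} are approximable. This completes the induction.

For $j=d$ we get an embedding of a $d$-dimensional cube which is a uniform limit of continuous maps into $Z_p$. By degree theory $Z_p$ contains a non-empty open set $O$. Then $\pi^{-1}(O)$ is an open subset of $W^u(p)$ contained in $Z$. Lemmas \ref{l:dense} and \ref{l:Z} give $Z=M$, a contradiction.
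\end{proof}

\subsection{The proof of Proposition \ref{p:exp}}
We need the bound $\|B(na_0,x)\|\ge e^{-o(n)}$, uniformly in $x$. H\"older continuity gives
\begin{equation}\label{e:holder}
\big|\,\|B(na_0,x)\|-\|B(na_0,x')\|\,\big|\le C^nd(x,x')^\theta .
\end{equation}
Let $N\ge\eta>0$ on an open set $O\subset W(p)$, and let $K\subset\pi^{-1}(O)$ be given by Lemma \ref{l:dense}. Below, $J$ is a large fixed integer.

First let $x\in K$. Take $c\in\Lambda$ within bounded distance of $-Jnb$, so that $\psi(\pm c)=o(n)$. By \eqref{e:N1} we have $\|B(na_0+c,\pi x)\|\ge\eta$, and so $\|B(na_0,c\pi x)\|\ge e^{-o(n)}$. The points $cx$ and $c\pi x$ are at distance at most $Ce^{-\gamma Jn}$, where $\gamma>0$ does not depend on $J$. For $J$ large, \eqref{e:holder} gives $\|B(na_0,cx)\|\ge e^{-o(n)}$. The identity
\begin{equation}\label{e:conj}
B(na_0,cx)=B(c,f^nx)\,B(na_0,x)\,B(-c,cx)
\end{equation}
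now yields the required bound on $K$.

Let $x\in M$ be arbitrary. Lemma \ref{l:dense}, applied to $f^{-Jn}x$, gives $x'\in K$ and a bounded $e\in A$ with $d(f^{Jn}x',ex)\le Ce^{-\gamma Jn}$. By the first case,
\[
\|B(na_0,f^{Jn}x')\|\ge e^{-\psi(Jna_0)}\|B((J+1)na_0,x')\|\ge e^{-o(n)} .
\]
By \eqref{e:holder} the same bound holds at $ex$, and by \eqref{e:conj} with $c=e$ it holds at $x$. \qed

\begin{coro}\label{c:split}
Part (1) of Theorem \ref{thm:main} holds.
\end{coro}
\begin{proof}
Apply Proposition \ref{p:exp} for all $m$, and put $\beta_0=0$. The $m$-th singular value of $Df^n|_{E^\chi_x}$ has exponential growth rate $(\beta_m-\beta_{m-1})\chi(a_0)$, uniformly in $x$. By \cite[Theorem A]{BGo}, a uniform exponential gap between consecutive singular values gives a dominated splitting of that index. So $E^\chi$ is a continuous sum of $f$-invariant subbundles, on each of which $f$ has a single uniform exponent.

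Each subbundle is characterized by its forward and backward growth rates, so it is $A$-invariant. Its function $\bar\ell$ from Lemma \ref{l:growth} takes opposite values at $a_0$ and $-a_0$, so it is a linear functional $\lambda$, proportional to $\chi$. That lemma, applied to $a$ and $-a$, gives the stated estimate.

We do this for every $\chi$. For a generic $a\in A$ the numbers $\lambda(a)$ are distinct and non-zero. The resulting splitting of $TM$ has uniform spectral gaps for $\al(a)$, so it is H\"older \cite[Section 19.1]{KH}.
\end{proof}

\section{Regularity of invariant sections}\label{s:smooth}

Let $\cT$ be a smooth vector bundle over $M$ with a smooth lift of $\al$. We say that $\cT$ has \emph{constant exponents} if it is a continuous invariant sum of subbundles $\cT_\lambda$, indexed by linear functionals, with $\|a|_{\cT_\lambda}\|\le e^{\lambda(a)+o(|a|)}$ uniformly. By Corollary \ref{c:split}, all tensor bundles have constant exponents. A continuous invariant section is bounded, so it takes values in $\cT_0$.

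\begin{prop}\label{p:smooth}
If $\cT$ has constant exponents, then every H\"older invariant section $\sigma$ of $\cT$ is smooth.
\end{prop}

By Lemma \ref{l:journe} it is enough to prove uniform smoothness along $W=W^\chi$ for a given $\chi$. We return to the notation of Section \ref{s:leaf}.

\subsection{The section on the unstable leaf of $p$}
Let $\cV$ be the sum of the $\cT_\lambda$ with $\lambda\in\RR\chi$. It is uniformly smooth along $W$. Indeed, take $b'\in H$ on which no other exponent of $\cT$ vanishes. Then $\cV$ is the transverse intersection of $\bigoplus_{\lambda(b')\ge0}\cT_\lambda$ and $\bigoplus_{\lambda(b')\le0}\cT_\lambda$. Lemma \ref{l:section} applies to these two bundles, using elements $a$ with $\chi(a)>0$ and direction close to $b'$ and to $-b'$ respectively.

\begin{lemma}\label{l:linear}
There are a finite dimensional space $V_0$ and a smooth family of linear maps $\Pi_x\colon\cT_x\to V_0$, $x\in W^u(p)$, injective on $\cV_x$, such that $\hat\sigma(x)=\Pi_x\sigma(x)$ has the following properties.
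\begin{enumerate}
\item $\hat\sigma=\hat\sigma\circ\pi$.
\item The coordinates of $\hat\sigma|_{W(p)}$ span a space of functions which is invariant under $\phi_t$, and $\phi_t$ acts on it smoothly in $t$.
\end{enumerate}
\end{lemma}
\begin{proof}
Consider the operator $f_*$ on smooth sections of $\cT^*$ over $W^u(p)$. Let $\varepsilon>0$ be smaller than the modulus of every eigenvalue of $f$ on $\cT^*_p$. If $r$ is large and a section $\xi$ has zero $r$-jet at $p$, then $f_*^n\xi=O((\varepsilon/2)^n)$ on compact sets, together with all derivatives. For the $C^0$ norm this holds because $f^{-1}$ is a contraction, and for the derivatives it follows from \eqref{e:LY} applied to a power of $f$.

Let $P$ be the factor of the characteristic polynomial of $f_*$ on $r$-jets at $p$ formed by the roots of modulus at least $\varepsilon$. By Neumann series, $P(f_*)$ is invertible on the sections with zero $r$-jet. Hence the kernel of $P(f_*)$ on sections maps isomorphically to its kernel on jets. Call the former $V^*$. It is finite dimensional and $\Lambda$-invariant, and by the choice of $\varepsilon$ it maps onto $\cT^*_p$.

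Evaluation gives a smooth $\Lambda$-equivariant map $\cT_x\to V$, which is injective at $p$. Let $V_0\subset V$ be the sum of the joint generalized eigenspaces of $\Lambda$ whose Lyapunov functionals lie in $\RR\chi$. Let $\Pi_x$ be evaluation followed by the equivariant projection to $V_0$. It is injective on $\cV_x$ at $p$, hence near $p$, and hence everywhere by equivariance under $f$.

The map $\hat\sigma$ is locally H\"older and $\Lambda$-equivariant. Take $c_n\in\Lambda$ with $|c_n+nb|$ bounded. The norm of $-c_n$ on $V_0$ grows at most polynomially. The points $c_n\pi x$ stay in a compact part of $W(p)$, and $c_nx$ is exponentially close to $c_n\pi x$ along $W^{uu}$. Therefore
\[
|\hat\sigma(x)-\hat\sigma(\pi x)|\le Cn^C\,|\hat\sigma(c_nx)-\hat\sigma(c_n\pi x)|\to0,
\]
which is (1). The space in (2) is a finite dimensional $\Lambda$-invariant space of continuous functions. It is closed, so it is invariant under $\phi_t$. Finally, a continuous one-parameter group of matrices is smooth.
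\end{proof}

Since $\cV$ is smooth along $W$, the section $\sigma$ and the map $\hat\sigma$ have the same regularity along any submanifold of a leaf of $W$ in $W^u(p)$.

\subsection{The second induction}
Let $\Omega^q\subset\bigwedge^q(E^\chi)^*$ be the Lyapunov subbundle on which $f$ has the largest exponent. Write $E^{<\lambda}$ for the sum of the Lyapunov subbundles of $E^\chi$ which are slower than $E_\lambda$. For $q\ge1$,
\[
\Omega^q=\det(E^{<\lambda})^*\otimes\textstyle\bigwedge^iE_\lambda^*,\qquad q=\dim E^{<\lambda}+i,\quad 1\le i\le\dim E_\lambda .
\]
Call a $j$-box \emph{good} if $\sigma$ is smooth along its plaques, with derivatives of each order bounded on the box, and if its conormal form has a non-zero component in $\Omega^{d-j}$ at every point. Every $0$-box is good.

\begin{lemma}\label{l:good}
A good $j$-box with $j<d$ has a good enlargement.
\end{lemma}
\begin{proof}
We use the notation of Section \ref{ss:enlarge}.

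\emph{Step 1: the foliations $\ker\omega_n$ have bounded geometry.}
By \eqref{e:pi} and continuity of the $E_\lambda$, the map $D\pi$ preserves the Lyapunov splitting of $E^\chi$. So the form transported to $z$ has a non-zero component in $\Omega^q$, and the direction of $\omega_n(0)$ approaches $\Omega^q_p$. The ratio between the norm of $f^l$ on $\bigwedge^q(E^\chi_p)^*$ and its conorm on $\Omega^q_p$ is at most polynomial in $l$, while $Df^{-l}|_{E^\chi_p}$ is exponentially small. We may therefore take a power of $f$, and $\delta$ small, so that
\[
\|\textstyle\bigwedge^qDF_n\|_0\,\|F_n\|_1\le\frac14\,|\omega_{n+1}(0)|/|\omega_n(0)|
\]
for all large $n$. The forms $u_n=\omega_n/|\omega_n(0)|$ then satisfy
\[
\|u_{n+1}\|_1\le\tfrac14\|u_n\|_1+C\|u_n\|_0,\qquad\|u_n\|_0\le1+\delta\|u_n\|_1,
\]
where $C$ does not increase when $\delta$ decreases. Take $C\delta\le\frac18$. For large $n$ we get $\|u_n\|_1\le2C$ and $|u_n|\ge\frac34$ on $\BB$. By Lemma \ref{l:LY} the $u_n$ are bounded in $C^\infty$, and so are the plane fields $\ker\omega_n$. A limit $\omega$ as in Lemma \ref{l:limit} vanishes nowhere, and $\omega(0)\in\Omega^q_p$.

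\emph{Step 2: $\sigma$ is smooth along $\ker\omega$.}
Trivialize $\cT$ near $p$ and put $\sigma_n=\sigma\circ\kappa_n$. By goodness and Lemma \ref{l:linear}(1), each $\sigma_n$ has bounded derivatives along $\ker\omega_n$. Invariance gives $\sigma_{n+1}=G_n\cdot(\sigma_n\circ F_n)$, with $G_n$ bounded in $C^\infty$. Also $\sigma_n\to\sigma$ uniformly on $\BB$. By Step 1 and Lemma \ref{l:LY}, the derivatives of $\sigma_n$ along $\ker\omega_n$ are bounded independently of $n$. Property (P) now shows that $\sigma$ is smooth along $\ker\omega$, with locally bounded derivatives. By Lemma \ref{l:linear}(2), it is smooth, with bounded derivatives, along the plaques of any enlargement \eqref{e:enlarge}.

\emph{Step 3: the choice of $x_0$.}
By the description of $\Omega^q$, there is a vector $v\in E^\chi_p$ with $0\ne\iota_v\omega(0)\in\Omega^{q-1}_p$. For $x_0=\varepsilon DX(p)^{-1}v$ we have
\[
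\iota_X\omega(x_0)=\varepsilon\,\iota_v\omega(0)+O(\varepsilon^2).
\]
The Lyapunov splitting is continuous. So for small $\varepsilon>0$ this form has a non-zero component in $\Omega^{q-1}_{x_0}$. A small enlargement centered at $x_0$ is then good.
\end{proof}

\subsection{The proof of Proposition \ref{p:smooth}}
By Lemma \ref{l:good} there is a good $d$-box. So $\sigma|_{W(p)}$ is smooth on a non-empty open set $O$. Let $K\subset\pi^{-1}(O)$ be given by Lemma \ref{l:dense}. By Lemma \ref{l:linear}(1), for some small $\rho>0$ the derivatives of $\sigma$ along the balls $W_\rho(x)$, $x\in K$, are uniformly bounded. Pass to a power of $f$ with $\|Df^{-1}|_{E^\chi}\|\le\frac14$, and apply Lemma \ref{l:LY} in leafwise exponential charts along the orbit of $x$. We get bounds along $W_\rho(f^nx)$ which are uniform in $n\ge0$ and $x\in K$.

Given $x\in M$, apply Lemma \ref{l:dense} to $f^{-n}x$. It gives $x_n\in K$ and bounded $e_n\in A$ with $\al(-e_n)f^nx_n\to x$. By continuity of $\sigma$ and the Arzel\`a--Ascoli theorem, the bounds pass to the local leaf of $x$. So $\sigma$ is uniformly smooth along $W$. \qed

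\section{Proof of the main results}\label{s:proofs}

\subsection{Proof of Theorem \ref{thm:main}}
Part (1) is Corollary \ref{c:split}. The projections to the $E_\lambda$ are H\"older invariant sections of $\mathrm{End}(TM)$, so they are smooth by Proposition \ref{p:smooth}.

We define a connection on $E_\lambda$ one direction at a time. Given a Lyapunov functional $\mu\neq0$, take $g=\al(a)$ with $\mu(a)>0$, and a smooth partial connection $\nabla'$ on $E_\lambda$ in the directions of $E_\mu$. Two such partial connections differ by a section of $E_\mu^*\otimes\mathrm{End}(E_\lambda)$, and $g_*$ contracts this bundle. Hence $g_*^{n+1}\nabla'-g_*^n\nabla'$ tends to zero exponentially in $C^0$, while its $C^1$ norm grows at most exponentially. So $g_*^n\nabla'$ has a H\"older limit. It is the unique continuous $g$-invariant partial connection, and therefore it is $A$-invariant. If $A=\RR^k$, let $Y_a$ be the vector field generating $t\mapsto\al(ta)$, and put $\nabla_{Y_a}=\mathcal L_{Y_a}$.

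We obtain a H\"older invariant connection on $E_\lambda$, that is, a H\"older invariant splitting of the jet sequence
\[
0\to T^*M\otimes E_\lambda\to J^1E_\lambda\to E_\lambda\to0 .
\]
This splitting shows that the smooth bundle $\mathrm{Hom}(E_\lambda,J^1E_\lambda)$ has constant exponents, and it is itself an invariant section of that bundle. By Proposition \ref{p:smooth} it is smooth. Let $\nabla$ be the direct sum of these connections and of the connection on $E^0$ for which the $Y_a$ are parallel.

Every smooth invariant tensor $S$ is parallel. Indeed, $S$ lies in the subbundle $\cT_0$ of its tensor bundle, and this subbundle is parallel. So $\nabla S$ is an invariant section of $T^*M\otimes\cT_0$. Its components in $E_\mu^*\otimes\cT_0$, $\mu\ne0$, vanish because these bundles have non-zero exponents. Along the orbits, $\nabla_{Y_a}S=\mathcal L_{Y_a}S=0$. In particular the torsion and the curvature are parallel, which proves (2).

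For (3), let $f$ be an Anosov element. Its periodic points are dense and $M$ is connected, so it is transitive. Benoist and Labourie \cite{BL} proved that a transitive Anosov diffeomorphism which has smooth stable and unstable distributions and preserves a smooth connection is smoothly conjugate to a hyperbolic automorphism of an infranilmanifold. By (2) this applies to $f$. On the nilmanifold cover given by the Fitting subgroup, each $\al(a)$ has finitely many lifts, so a lift commutes with a power of a lift of $f$. A homeomorphism of a nilmanifold which commutes with a hyperbolic affine map is affine \cite{Wa}. Hence $\al$ is affine. \qed

\subsection{Proof of Theorem \ref{thm:Z} and Corollary \ref{cor:two}}
The periodic points of a transitive Anosov element are dense. Those of a given period form a finite $\al$-invariant set, so they are periodic for $\al$. A non-zero element of $\ZZ^k\cap\ker\chi$ would have subexponential growth on $E^\chi$ in both time directions, by Lemma \ref{l:growth}, and would not be Anosov. So each $\chi$ is injective on $\Lambda_p$. Since $k\ge2$, its image is dense. Thus every wall is irrational at every periodic point, $(*)$ holds, and Theorem \ref{thm:main}(3) applies.

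In Corollary \ref{cor:two}, the derivatives of the elements of $\Lambda_p$ commute with a matrix having distinct eigenvalues, so they are simultaneously diagonalizable. Each $E^\chi_p$ lies in the stable or in the unstable space of $f$, so a power of $f$ contracts it without resonances. By Remark \ref{rem:criteria}, $p$ is shear-free. \qed

\subsection{Proof of Theorem \ref{thm:R}}
Let $T$ and $R$ be the torsion and the curvature of $\nabla$, and fix $o\in M$. Consider the linear isomorphisms $T_oM\to T_xM$, $x\in M$, which preserve the $E_\lambda$, the $Y_a$, $T$ and $R$. All these objects are parallel. So these frames form a principal bundle over $M$ to which $\nabla$ reduces. Its structure group is real algebraic and has finitely many components. Let $L_0$ be the identity component, and let $P$ be a connected component of the bundle. Then $P/L_0$ is a finite cover of $M$.

The tangent bundle of $P$ is trivialized by the standard horizontal fields $\tilde v$, $v\in T_oM$, and the fundamental fields $\xi^*$, $\xi\in\mathrm{Lie}(L_0)$. The structure equations \cite[Chapter III]{KN} read
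\[
[\xi^*,\tilde v]=\widetilde{\xi v},\qquad[\tilde u,\tilde v]=-\widetilde{T_o(u,v)}-R_o(u,v)^* .
\]
So these fields span a Lie algebra of dimension $\dim P$.

This algebra is spanned by complete fields. The fundamental fields are complete. So are the horizontal fields of the $Y_a(o)$, because the orbits of $Y_a$ are geodesics. Finally, a geodesic with initial vector in $E_\lambda$ exists for as long as we like, since $\al$ preserves $\nabla$ and can make that vector arbitrarily short.

By the theorem of Palais \cite{Pal}, a finite dimensional Lie algebra generated by complete vector fields integrates to an action of a simply connected Lie group $G$. This action on $P$ is transitive and locally free, so $P=G/\Gamma$ with $\Gamma$ discrete. Let $L$ be the connected subgroup generated by the fundamental fields. Its orbits are the fibers of $P\to P/L_0$. It is the identity component of the stabilizer of a fiber, so it is closed.

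The horizontal fields of the $Y_a(o)$ commute with one another, because $T$ and $R$ vanish on $E^0\times E^0$. They commute with $L$, because $L_0$ fixes the vectors $Y_a(o)$. They project to the fields $Y_a$. Hence they define a homomorphism from $\RR^k$ to the centralizer of $L$, and the induced action on $P/L_0=L\backslash G/\Gamma$ is the lift of $\al$. \qed

\end{document}
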